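\documentclass[reqno,12pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{hyperref}
\usepackage[margin=1.3in]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\f}{\mathbf{f}}
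\newcommand{\g}{\mathbf{g}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\be}{\boldsymbol{\beta}}
\newcommand{\ga}{\boldsymbol{\gamma}}
\newcommand{\ta}{\boldsymbol{\tau}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[The Oppenheim conjecture in prime variables]{The Oppenheim conjecture in prime variables for forms of any degree}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $F \in \RR[x_1,\ldots,x_n]$ be a form of degree $d \geq 2$ which is not a multiple of a rational form, and whose singular locus has codimension at least $42d2^d$. If $F$ changes sign on the positive orthant, we prove that its values at points with prime coordinates are dense in $\RR$, with an asymptotic formula for the number of them in an interval. We also prove the analogue in primes of the Davenport--Lewis gap conjecture for forms of this rank, and an asymptotic formula for systems of real polynomials.
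\end{abstract}

\maketitle
\thispagestyle{empty}
\setcounter{tocdepth}{1}

\tableofcontents

\section{Introduction}\label{s:intro}

Let $F \in \RR[x_1,\ldots,x_n]$ be a form of degree $d \geq 2$. We call $F$ \emph{irrational} if it is not a real multiple of a form with rational coefficients. This paper concerns the values of such a form at \emph{prime points} $\p = (p_1,\ldots,p_n)$, that is, points all of whose coordinates are prime. For a bounded interval $I$ of length $|I|>0$, put
$$
N_F(I;P) = \#\{ \p \in [1,P]^n : F(\p) \in I \}.
$$

For quadratic forms at integer points the picture is well understood. The Oppenheim conjecture, proved by Margulis~\cite{margulis}, states that a nondegenerate indefinite irrational quadratic form in $n \geq 3$ variables takes a dense set of values. Eskin, Margulis and Mozes~\cite{emm} gave an asymptotic formula, valid in particular for all $n \geq 5$. In the positive definite case, Davenport and Lewis~\cite{dl} conjectured that the gaps between successive values tend to zero. This was proved by Bentkus and G\"otze~\cite{bg} for $n \geq 9$ and by G\"otze~\cite{gotze} for $n \geq 5$.

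At prime points, the results in the literature concern additive forms and rest on the method of Davenport and Heilbronn~\cite{dh}. Schwarz~\cite{schwarz} treated the forms $\lambda_1p_1^d + \cdots + \lambda_np_n^d$ with $n$ large in terms of $d$. Quantitative versions are due to Ramachandra~\cite{ramachandra}, Vaughan~\cite{vaughan}, and Cook and Harman~\cite{cookharman}, and Ghosh and Kumaraswamy~\cite{gk} studied a family of diagonal ternary forms on average. For general forms, the known results concern equations with integer coefficients. Cook and Magyar~\cite{cook} counted the prime solutions of $F(\x)=0$ when $n - \dim V_F^*$ is large in terms of $d$, where
$$
V_F^* = \{ \z \in \CC^n : \nabla F(\z) = \0 \}.
$$
Liu and Zhao~\cite{liuzhao} reduced the required codimension to order $d^24^d$. Diao and Yamagishi~\cite{dy} showed that $n \geq 24d^42^d$ suffices for nonsingular forms of degree $d \geq 4$.

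We prove the analogue of the Oppenheim conjecture at prime points for general forms of every degree. No Diophantine condition is imposed on the coefficients.

\begin{theorem}\label{t:main}
Let $F \in \RR[x_1,\ldots,x_n]$ be an irrational form of degree $d \geq 2$ with
\begin{equation}\label{rank}
n - \dim V_F^* \geq 42\, d\, 2^d.
\end{equation}
Suppose that $F$ takes both positive and negative values on $(0,\infty)^n$. Then there exists $c_F>0$ such that, for every bounded interval $I$ of positive length,
$$
N_F(I;P) \sim c_F\, |I|\, \frac{P^{n-d}}{(\log P)^n} \qquad (P \to \infty).
$$
In particular, the values of $F$ at prime points are dense in $\RR$.
\end{theorem}

Irrationality and the change of sign are both necessary for density. The bound \eqref{rank} is within an absolute constant factor of Birch's condition~\cite{birch} for integer zeros of integral forms. The next result covers definite forms.

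\begin{theorem}\label{t:gaps}
Let $F$ be an irrational form of degree $d \geq 2$ which satisfies \eqref{rank} and takes a positive value on $(0,\infty)^n$. Then
$$
\inf_{\p} |F(\p) - \tau| \to 0 \qquad (\tau \to +\infty).
$$
In particular, if $F$ is positive definite, then the gaps between its successive values at prime points tend to zero.
\end{theorem}

Under a mild Diophantine condition the interval may shrink polynomially.

\begin{theorem}\label{t:power}
Let $F$ be as in Theorem~\ref{t:main}. Suppose that the ratio of some two coefficients of $F$ is irrational and is not a Liouville number. Then there exists $\eta>0$ such that, for every $\tau \in \RR$, the inequality
$$
|F(\p) - \tau| < \bigl(\max_i p_i\bigr)^{-\eta}
$$
holds for infinitely many prime points $\p$.
\end{theorem}

The additional hypothesis is automatic when the coefficients of $F$ are algebraic. Theorems~\ref{t:main} and~\ref{t:gaps} are deduced from Theorem~\ref{t:asymptotic}, which is an asymptotic formula for $R$ real polynomials of degree $d$. It allows any mixture of equations and inequalities, and for nonsingular systems it requires $n \geq 99Rd2^d$.

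There are two obstacles to adapting the work on equations. First, for a real form we have no description of the frequencies at which the exponential sum is large that is precise enough to bound their measure. Second, the uniform saving on the minor arcs may tend to infinity arbitrarily slowly, so the mean value estimate must not lose even a logarithm.

Our main tool, Proposition~\ref{p:mean}, deals with both. It is a sharp bound for a moment of order \emph{less than one} of the exponential sum, with an arbitrary bounded weight on each variable. As in Liu and Zhao~\cite{liuzhao}, we divide the variables into three blocks and remove the weights by the Cauchy--Schwarz inequality. In our argument each block gives a saving through almost orthogonality in the frequency, in the manner of Hal\'asz, Montgomery and Bourgain~\cite{bourgain}, so no property of the weights is used. The orthogonality comes from the repulsion principle of Bentkus and G\"otze~\cite{bg}, M\"uller~\cite{muller} and Rydin Myerson~\cite{myerson}. This requires a bound for the auxiliary inequality of~\cite{myerson} in a shrunken form, which we prove by a determinant argument in the spirit of Bombieri and Pila~\cite{bp}. Finally, we replace the primes by a periodic weight through a chain of Cram\'er approximants, as is done for ergodic averages in~\cite{kmtt}.

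Throughout, $P$ is a large integer, $e(t) = e^{2\pi i t}$, and $\ve>0$ is arbitrarily small. We write $|\cdot|$ for the supremum norm and $\|\cdot\|$ for the distance, in this norm, to the nearest integer vector. A box is a product of intervals. The symbol $\EE$ denotes an average in which each coordinate runs over $\{1,\ldots,P\}$. Implied constants may depend on the fixed data, such as $F$ and $\ve$.

\section{Preliminaries}\label{s:prelim}

For a real form $G$ of degree $d$ in $m$ variables, put $\rk G = m - \dim V_G^*$. The zero form has rank $0$, and the rank does not change if we add variables on which $G$ does not depend. The singular loci are cones and $V_G^* \cap V_H^* \subseteq V_{G+H}^*$, so
\begin{equation}\label{subadd}
\rk(G+H) \leq \rk G + \rk H.
\end{equation}

From now on, $\F = (F_1,\ldots,F_R)$ is a fixed system of real polynomials of degree $d \geq 2$ in $n$ variables with $\F(\0)=\0$. Let $\f = (f_1,\ldots,f_R)$ be their homogeneous parts of degree $d$, and put
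$$
\sigma = \max_{\al \in \RR^R \setminus \{\0\}} \dim V^*_{\al\cdot\f}.
$$
We assume that
\begin{equation}\label{hyp}
\text{either}\quad R=1 \text{ and } n-\sigma \geq 42d2^d, \qquad \text{or}\quad n - 7\sigma \geq 98Rd2^d.
\end{equation}
In particular, $f_1,\ldots,f_R$ are linearly independent. If they define a smooth complete intersection in projective space, then $\sigma \leq R-1$, and so \eqref{hyp} holds for $n \geq 99Rd2^d$.

Fix a box $\mathcal{B} \subseteq (0,1]^n$ with nonempty interior. Let $\Lambda^*(x)$ be $\log x$ for $x$ prime and $0$ otherwise, and write $\Lambda^*(\x) = \Lambda^*(x_1)\cdots\Lambda^*(x_n)$. For $\al \in \RR^R$ we define
$$
S(\al) = \sum_{\x \in P\mathcal{B} \cap \ZZ^n} \Lambda^*(\x)\, e(\al\cdot\F(\x)).
$$

The major arcs are centred at the points of
$$
\Gamma = \{ \ba \in \RR^R : \ba\cdot\F \in \QQ[\x] \}.
$$
For $Q \geq 1$, let $\Gamma(Q)$ be the set of $\ba$ with $|\ba| \leq Q$ and $q\,\ba\cdot\F \in \ZZ[\x]$ for some positive integer $q \leq Q$. This set is finite, by linear independence. Put
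$$
\mathfrak{M}(Q) = \bigcup_{\ba \in \Gamma(Q)} \{ \al \in \RR^R : |\al - \ba| \leq QP^{-d} \}.
$$
For $\ba \in \Gamma$, choose $q \in \NN$ with $q\,\ba\cdot\F \in \ZZ[\x]$ and set
$$
\mathfrak{G}(\ba) = \frac{1}{\varphi(q)^n} \sum_{\h \in ((\ZZ/q\ZZ)^\times)^n} e(\ba\cdot\F(\h)).
$$
This does not depend on the choice of $q$. We also set
$$
\mathfrak{I}(\ga) = \int_{\mathcal{B}} e(\ga\cdot\f(\x)) \d\x, \qquad
\mathfrak{J}(\bnu) = \int_{\RR^R} \mathfrak{I}(\ga)\, e(-\ga\cdot\bnu) \d\ga .
$$
Finally, let $K:\RR^R \to \RR$ be smooth and compactly supported. We write $\widehat{K}(\al) = \int K(\mathbf{t})e(-\al\cdot\mathbf{t}) \d\mathbf{t}$ and
$$
\mathfrak{S}(\ta) = \sum_{\ba \in \Gamma} \mathfrak{G}(\ba)\, \widehat{K}(\ba)\, e(-\ba\cdot\ta).
$$

\begin{theorem}\label{t:asymptotic}
Suppose that $\F$ satisfies \eqref{hyp}. Then $\mathfrak{S}$ and $\mathfrak{J}$ converge absolutely, and
$$
\sum_{\x \in P\mathcal{B} \cap \ZZ^n} \Lambda^*(\x)\, K(\F(\x) - \ta)
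= \bigl( \mathfrak{S}(\ta)\, \mathfrak{J}(P^{-d}\ta) + o(1) \bigr) P^{n-Rd}
$$
as $P \to \infty$, uniformly in $\ta \in \RR^R$. The function $\mathfrak{J}$ is continuous. It is positive at $\bnu$ if $\f(\x) = \bnu$ has a nonsingular solution in the interior of $\mathcal{B}$.
\end{theorem}

\begin{remark}
If no nonzero real combination of $F_1,\ldots,F_R$ is rational, then $\Gamma = \{\0\}$ and $\mathfrak{S}(\ta) = \int K$. More generally, suppose that $F_1,\ldots,F_r$ have integer coefficients and $\Gamma = \QQ^r \times \{\0\}$. Take $\tau_1,\ldots,\tau_r \in \ZZ$ and $K = K_1 \otimes K_2$, where $K_1$ is supported in $(-1,1)^r$ and $K_1(\0)=1$. By Poisson summation, $\mathfrak{S}(\ta)$ is then $\int K_2$ times the usual singular series of the equations $F_i(\p) = \tau_i$ $(1 \leq i \leq r)$.
\end{remark}

We fix
\begin{equation}\label{kappa}
\kappa = 14R(d-1)2^d + 1 \qquad \text{and} \qquad \frac{2R(d-1)2^d}{\kappa} < \theta < \frac17 .
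\end{equation}
A \emph{unit cube} is a translate of $[0,1]^R$. A subset of $\RR^R$ is \emph{separated} if distinct points in it are at distance at least $P^{-d}$.

\section{Weyl sums with real coefficients}\label{s:weyl}

In Sections~\ref{ss:aux} and~\ref{ss:large}, we let $\g = (g_1,\ldots,g_R)$ be a fixed system of real forms of degree $d$ in $m$ variables such that
\begin{equation}\label{grank}
\rk(\be\cdot\g) \geq \kappa \qquad (\be \in \RR^R \setminus \{\0\}).
\end{equation}
For $\h = (\h_1,\ldots,\h_{d-1}) \in (\RR^m)^{d-1}$, put
$$
\Psi_{\be}(\h) = \nabla\, \partial_{\h_1} \cdots \partial_{\h_{d-1}} (\be\cdot\g) \in \RR^m,
$$
where $\partial_{\h_i}$ is the derivative in the direction $\h_i$. This is linear in $\be$ and in each $\h_i$, and as a function of any one $\h_i$ it is given by a symmetric matrix.

\subsection{The auxiliary inequality}\label{ss:aux}

For integral forms one counts the solutions of $\Psi_{\be}(\h)=\0$ by algebraic geometry. For real forms we use the following analogue of B\'ezout's theorem for inequalities.

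\begin{lemma}\label{l:bezout}
Let $\ell \geq 1$. Let $\mathcal{K}$ be a compact set of $m$-tuples $(\phi_1,\ldots,\phi_m)$ of real forms of degree $\ell$ in $\kappa$ variables, such that no tuple has a common zero in $\CC^\kappa \setminus \{\0\}$. Let $(\phi_1,\ldots,\phi_m) \in \mathcal{K}$, and let $\Phi_1,\ldots,\Phi_m$ be real polynomials with $\deg(\Phi_i - \phi_i) < \ell$. Then, for $B \geq 1$,
$$
\#\{ \y \in \ZZ^\kappa : |\y| \leq B,\ |\Phi_i(\y)| \leq 1 \ (1 \leq i \leq m) \} \ll B^{\ve}.
$$
The implied constant depends only on $\mathcal{K}$ and $\ve$.
\end{lemma}

\begin{proof}
Consider the condition that the ideal $(\phi_1,\ldots,\phi_m)$ contains all forms of degree $j$. It is open, it persists as $j$ increases, and by the Nullstellensatz each tuple in $\mathcal{K}$ satisfies it for some $j$. Hence it holds throughout $\mathcal{K}$ for some $j = j_0$. By induction on $j$, the products
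\begin{equation}\label{products}
\y^{\mathbf{b}} \phi_1^{k_1} \cdots \phi_m^{k_m} \quad \text{of degree } j, \qquad b_1 + \cdots + b_\kappa < j_0,
\end{equation}
span the forms of degree $j$. By compactness, each monomial of degree $j$ is a linear combination of these products with coefficients $O_j(1)$.

We may assume that $B$ is large. Let $q = \lceil B^{\ve} \rceil$ and write $\y = \y_0 + q\z$ with $\y_0 \in \{0,\ldots,q-1\}^\kappa$. Replacing $\Phi_i$ by $q^{-\ell}\Phi_i(\y_0 + q\z)$ does not change $\phi_i$. There are $O(B^{\kappa\ve})$ choices for $\y_0$, so it suffices to show that the set
$$
Y = \{ \z \in \ZZ^\kappa : |\z| \leq 2B,\ |\Phi_i(\z)| \leq q^{-\ell} \ (1 \leq i \leq m) \}
$$
has $O(1)$ elements.

Let $E_j \subseteq \RR^Y$ be the space of restrictions to $Y$ of polynomials of degree at most $j$, with $E_{-1}=0$. Put $h_j = \dim E_j/E_{j-1}$, so that $h_j \leq (j+1)^\kappa$. Let $j_1 = j_0(1+1/\ve)$, and fix an integer
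$$
D \geq j_1 + 1 + \sum_{0 \leq j < j_1} (j+1)^\kappa (j_1 - j).
$$
Suppose first that $h_D = 0$. Then $E_{D-1}$ is stable under multiplication by the coordinates, so it equals $\RR^Y$. Thus $\#Y \leq D^\kappa$, as required.

Now suppose that $h_D \geq 1$. For each $j \leq D$, choose $h_j$ monomials of degree $j$ which give a basis of $E_j/E_{j-1}$. Together they form a basis of $E_D$. We can therefore choose $\dim E_D$ points of $Y$ at which the matrix of values of these monomials has a nonzero determinant $\Delta$. Since $\Delta$ is an integer, $|\Delta| \geq 1$.

The determinant is unchanged if we add an element of $E_{j-1}$ to each chosen monomial of degree $j$, because this is a unipotent change of basis. So we may replace each such monomial by its expression in terms of \eqref{products}, with $\Phi_i$ in place of $\phi_i$. The new function is $O(B^{j_0}q^{j_0-j})$ on $Y$, and hence $O(B^{\ve(j_1-j)})$. It follows that
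$$
1 \leq |\Delta| \ll B^{\ve \sum_{j \leq D} h_j (j_1 - j)} \leq B^{-\ve},
$$
by the choice of $D$. This is impossible for large $B$.
\end{proof}

\begin{lemma}\label{l:count}
Uniformly for $|\be|=1$ and $B \geq 1$, we have
$$
\#\{ \h \in (\ZZ^m)^{d-1} : |\h| \leq B,\ |\Psi_{\be}(\h)| \leq 1 \} \ll B^{(d-1)m - \kappa + \ve}.
$$
\end{lemma}

\begin{proof}
Let $|\be_0|=1$. By \eqref{grank}, a general linear subspace of dimension $\kappa$ meets $V^*_{\be_0\cdot\g}$ only at the origin. Hence there is an integer $m \times \kappa$ matrix $M$ such that the components of $\nabla(\be\cdot\g)(M\y)$ have no common zero $\y \in \CC^\kappa \setminus \{\0\}$ when $\be=\be_0$. The same then holds for all $\be$ in a compact neighbourhood of $\be_0$. Finitely many such neighbourhoods cover $\{|\be|=1\}$, so we may work in one of them.

For any $\h'$, the polynomial map
$$
\y \mapsto \Psi_{\be}(\h'_1 + M\y, \ldots, \h'_{d-1} + M\y)
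$$
has degree $d-1$, with leading part $(d-1)!\,\nabla(\be\cdot\g)(M\y)$. By Lemma~\ref{l:bezout}, it has norm at most $1$ for $O(B^\ve)$ integer points $|\y| \leq B$. Each $\h$ to be counted can be written as $\h' + (M\y,\ldots,M\y)$, with $|\y| \leq B$ and $|\h'| \ll B$, in $\gg B^\kappa$ ways. Summing over the $O(B^{(d-1)m})$ choices of $\h'$ gives the result.
\end{proof}

\subsection{Large values}\label{ss:large}

For $\be \in \RR^R$ we define
\begin{equation}\label{Sigma}
\Sigma(\be) = \sup_{\mathcal{C},\, \psi} \Bigl| P^{-m} \sum_{\x \in \mathcal{C} \cap \ZZ^m} e\bigl(\be\cdot\g(\x) + \psi(\x)\bigr) \Bigr|,
\end{equation}
where $\mathcal{C}$ runs over boxes in $[1,P]^m$ and $\psi$ runs over real polynomials of degree less than $d$. Multiply one such sum by the conjugate of another and substitute $\x' = \x + \vv$. For fixed $\vv$, the variable $\x$ runs over a box, and so
\begin{equation}\label{repulsion}
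\Sigma(\be)\,\Sigma(\be') \leq 2^m\, \Sigma(\be - \be').
\end{equation}

\begin{lemma}\label{l:weyl}
Let $\ga \in \RR^R \setminus \{\0\}$, and suppose that $L = \min(P^d|\ga|, |\ga|^{-1}) \geq 1$. Then
$$
\Sigma(\ga) \ll L^{-\frac{\kappa}{(d-1)2^{d-1}} + \ve}.
$$
\end{lemma}

\begin{proof}
Weyl differencing $d-1$ times, as in~\cite[Lemma~2.1]{birch}, gives
$$
\Sigma(\ga)^{2^{d-1}} \ll P^{-(d-1)m} \sum_{|\h| < P} \Pi(\h), \qquad
\Pi(\h) = \prod_{i=1}^m \min\Bigl(1, \frac{1}{P\|\Psi_{\ga}(\h)_i\|}\Bigr).
$$
To avoid the usual logarithms, we apply H\"older's inequality and obtain
\begin{equation}\label{holder}
\Sigma(\ga)^{2^{d-1}(1+\ve)} \ll P^{-(d-1)m} \sum_{|\h| < P} \Pi(\h)^{1+\ve}.
\end{equation}
For $1 \leq B \leq P$, let
$$
\mathcal{N}(B) = \#\{ \h \in (\ZZ^m)^{d-1} : |\h| < B,\ \|\Psi_{\ga}(\h)\| < B^{d-1}P^{-d} \}.
$$

Divide $(\RR/\ZZ)^m$ into the cubes $P^{-1}(\mathbf{k} + [0,1)^m)$, where $\mathbf{k}$ runs over a system of residues modulo $P$ with $|\mathbf{k}| \leq P/2$. Fix $\h_1,\ldots,\h_{d-2}$. If two values of $\h_{d-1}$ lie in the same orthant and send $\Psi_{\ga}$ to the same cube, then their difference gives a tuple counted by $\mathcal{N}(P)$. So each cube contains $\Psi_{\ga}(\h)$ for at most $2^m\mathcal{N}(P)$ tuples $\h$, and for these $\Pi(\h) \ll \prod_i (1+|k_i|)^{-1}$. The sum in \eqref{holder} is therefore $O(\mathcal{N}(P))$.

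Next we use Davenport's shrinking lemma~\cite[Lemma~12.6]{davenport}. For a real symmetric $m\times m$ matrix $A$ and $a>1$, let $U(Z)$ be the number of $\uu \in \ZZ^m$ with $|\uu| < aZ$ and $\|A\uu\| < Z/a$. The lemma states that $U(Z_2) \ll_m (Z_2/Z_1)^m U(Z_1)$ for $0 < Z_1 \leq Z_2 \leq 1$. We apply it to $\h_i$ for $i = 1,\ldots,d-1$ in turn, with $Z_2 = (B/P)^{(i-1)/2}$, $a = P/Z_2$ and $Z_1 = Z_2B/P$. This gives $\mathcal{N}(P) \ll (P/B)^{(d-1)m}\mathcal{N}(B)$, and hence
\begin{equation}\label{shrunk}
\Sigma(\ga)^{2^{d-1}(1+\ve)} \ll B^{-(d-1)m} \mathcal{N}(B).
\end{equation}

Define $B$ by $B^{d-1} = cL$, where $0<c\leq 1$ is small in terms of $\g$. We have $B \leq P$ because $L \leq P^{d/2}$, and we may assume that $B \geq 1$ because $\Sigma \leq 1$. If $|\h| < B$, then $|\Psi_{\ga}(\h)| \ll |\ga|B^{d-1} \leq c$, so $\|\Psi_{\ga}(\h)\| = |\Psi_{\ga}(\h)|$. Every $\h$ counted by $\mathcal{N}(B)$ thus satisfies
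$$
|\Psi_{\ga/|\ga|}(\h)| \leq \frac{B^{d-1}}{P^d|\ga|} \leq 1.
$$
By Lemma~\ref{l:count}, the right-hand side of \eqref{shrunk} is $O(B^{-\kappa+\ve})$, which proves the lemma.
\end{proof}

\begin{lemma}\label{l:large}
Let $\mathcal{A}$ be a separated subset of a unit cube, and let $0 < \eta \leq 1$. Then
$$
\sum_{\be \in \mathcal{A}} \min(\eta, \Sigma(\be)) \ll \eta^{1-\theta},
$$
uniformly in the position of the cube.
\end{lemma}

\begin{proof}
Let $0 < t \leq 1$ and $\mathcal{A}_t = \{\be \in \mathcal{A} : \Sigma(\be) \geq t\}$. By \eqref{repulsion}, Lemma~\ref{l:weyl} and \eqref{kappa}, there is a number $X$ with $1 \leq X \ll t^{-\theta/(2R)}$ such that any $\be,\be' \in \mathcal{A}_t$ satisfy
$$
|\be - \be'| \leq XP^{-d} \qquad \text{or} \qquad |\be - \be'| \geq X^{-1}.
$$
Cover the unit cube by $O(X^R)$ cubes of side less than $X^{-1}$. The points of $\mathcal{A}_t$ in any one of these are within $XP^{-d}$ of each other, so there are $O(X^R)$ of them. Hence $\#\mathcal{A}_t \ll t^{-\theta}$. The sum in the statement equals $\int_0^\eta \#\mathcal{A}_t \d t$, and the bound follows.
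\end{proof}

\subsection{Equidistribution and primes}\label{ss:primes}

We need the quantitative form of Weyl's equidistribution theorem.

\begin{lemma}\label{l:inverse}
Let $\psi(\x) = \sum_{\mathbf{j}} \psi_{\mathbf{j}}\x^{\mathbf{j}}$ be a real polynomial of degree at most $d$ in $m$ variables. Let $H \in \NN$ and $0 < \delta \leq 1/2$, and suppose that
$$
\Bigl| \sum_{\x \in \mathcal{C} \cap \ZZ^m} e(\psi(\x)) \Bigr| \geq \delta H^m
$$
for some box $\mathcal{C} \subseteq [1,H]^m$. Then there is a positive integer $q \leq \delta^{-C}$ such that
$$
\|q\psi_{\mathbf{j}}\| \leq \delta^{-C}H^{-(j_1+\cdots+j_m)} \qquad (\mathbf{j} \neq \0),
$$
where $C$ depends only on $d$ and $m$.
\end{lemma}

\begin{proof}
By inclusion--exclusion we may assume that $\mathcal{C} = \prod_i [1,H_i]$, at the cost of replacing $\delta$ by $2^{-m}\delta$. Then $H_i \gg \delta H$ for all $i$. The result is now~\cite[Lemma~2.1]{tz}, since the conclusion is trivial when $H \ll \delta^{-O(1)}$.
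\end{proof}

For $z \geq 2$, the Cram\'er approximant is defined by
$$
\Lambda_z(x) = \frac{W_z}{\varphi(W_z)}\, \mathbf{1}_{\gcd(x,W_z)=1}, \qquad W_z = \prod_{p<z} p.
$$
Thus $\Lambda_2 = 1$, and $\Lambda_z \ll \log z$ by Mertens' theorem. The next lemma combines a theorem of Matom\"aki, Shao, Tao and Ter\"av\"ainen~\cite{mstt} with a stability property of $\Lambda_z$ of the kind proved in~\cite{kmtt}. The details are given in Appendix~\ref{A}.

\begin{lemma}\label{l:cramer}
Let $A>0$ and $2 \leq z \leq \exp((\log P)^{1/10})$. Then
$$
\sum_{x \in J \cap \ZZ} \bigl(\Lambda^*(x) - \Lambda_z(x)\bigr) e(\psi(x)) \ll_{A,d} P\bigl( z^{-1/2} + (\log P)^{-A} \bigr),
$$
uniformly over intervals $J \subseteq [1,P]$ and $\psi \in \RR[x]$ of degree at most $d$.
\end{lemma}

\section{The minor arcs}\label{s:minor}

The goal of this section is the following theorem.

\begin{theorem}\label{t:minor}
Suppose that $\F$ satisfies \eqref{hyp}. Then
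\begin{equation}\label{L1}
\int_{\mathfrak{c}} |S(\al)| \d\al \ll P^{n-Rd},
\end{equation}
uniformly over unit cubes $\mathfrak{c}$. Moreover, for each fixed unit cube $\mathfrak{c}$,
\begin{equation}\label{minor}
\lim_{Q \to \infty}\, \limsup_{P \to \infty}\, P^{Rd-n} \int_{\mathfrak{c} \setminus \mathfrak{M}(Q)} |S(\al)| \d\al = 0.
\end{equation}
\end{theorem}

Given functions $w_1,\ldots,w_n : \{1,\ldots,P\} \to \CC$, put
$$
\mathcal{S}(\al) = \EE_{\x}\, w_1(x_1)\cdots w_n(x_n)\, e(\al\cdot\F(\x)).
$$
Our mean value estimate is as follows.

\begin{proposition}\label{p:mean}
Suppose that $\F$ satisfies \eqref{hyp}. There exists $\varrho \in (0,1)$, depending only on $d$ and $R$, such that
$$
\int_{\mathfrak{c}} |\mathcal{S}(\al)|^{\varrho} \d\al \ll P^{-Rd},
$$
uniformly over unit cubes $\mathfrak{c}$ and functions $w_i$ with $|w_i| \leq 1$.
\end{proposition}

We first divide the variables into three consecutive blocks, $\x = (\x_1,\x_2,\x_3)$. Given such a partition, we write $\f = \g^{(1)} + \g^{(2)} + \g^{(3)}$, where
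\begin{align*}
\g^{(1)}(\x_1) &= \f(\x_1,\0,\0), \\
\g^{(2)}(\x_1,\x_2) &= \f(\x_1,\x_2,\0) - \f(\x_1,\0,\0), \\
\g^{(3)}(\x_1,\x_2,\x_3) &= \f(\x_1,\x_2,\x_3) - \f(\x_1,\x_2,\0).
\end{align*}

\begin{lemma}\label{l:partition}
The partition can be chosen so that each of $\g^{(1)}$, $\g^{(2)}$ and $\g^{(3)}$ satisfies \eqref{grank}.
\end{lemma}

\begin{proof}
Suppose that the first alternative in \eqref{hyp} holds, so that $R=1$ and $\rk f_1 \geq 3\kappa+2$. Let $r(i) = \rk f_1(x_1,\ldots,x_i,0,\ldots,0)$. Two consecutive restrictions differ by a form $x_iH$. This form is singular along $x_i = H = 0$, so it has rank at most $2$. Hence $r(0)=0$ and $r(i) \leq r(i-1)+2$, by \eqref{subadd}. We can therefore find $i_1 < i_2 < n$ with
$$
\kappa \leq r(i_1) \leq \kappa+1 \qquad \text{and} \qquad 2\kappa+1 \leq r(i_2) \leq 2\kappa+2.
$$
Let the first two blocks end at $x_{i_1}$ and $x_{i_2}$. By \eqref{subadd}, all three forms then have rank at least $\kappa$.

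Under the second alternative we have $n \geq 7k$, where $k = \sigma+\kappa$. Take blocks of sizes $n_1 = n-3k$, $n_2 = 2k$ and $n_3 = k$, and put $m_j = n_1 + \cdots + n_j$. Let $\be \neq \0$, and let $G_j$ be the restriction of $\be\cdot\f$ to the first $m_j$ variables. The cone $V^*_{G_j} \times \{\0\}$, cut by the remaining $n-m_j$ partial derivatives of $\be\cdot\f$, lies in $V^*_{\be\cdot\f}$. Thus $\dim V^*_{G_j} \leq \sigma + n - m_j$. Since $\rk G_{j-1} \leq m_{j-1}$, it follows from \eqref{subadd} that
$$
\rk(\be\cdot\g^{(j)}) \geq \rk G_j - \rk G_{j-1} \geq n_j - (n-m_j) - \sigma \geq k - \sigma = \kappa. \qedhere
$$
\end{proof}

We fix this partition and assume that $|w_i| \leq 1$. Let $w(\x_j)$ be the product of the $w_i(x_i)$ over the variables in the $j$th block. We average over one block at a time, by setting
\begin{align*}
\mathcal{S}_3(\al;\x_1,\x_2,\x_3) &= e(\al\cdot\F(\x)), \\
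\mathcal{S}_{j-1}(\al;\x_1,\ldots,\x_{j-1}) &= \EE_{\x_j}\, w(\x_j)\, \mathcal{S}_j(\al;\x_1,\ldots,\x_j) \qquad (j = 3,2,1).
\end{align*}
Let
$$
T_j(\al) = \EE_{\x_1,\ldots,\x_j} |\mathcal{S}_j(\al;\x_1,\ldots,\x_j)|^2.
$$
Then $T_0 = |\mathcal{S}|^2$ and $T_3 = 1$. The next lemma shows that each averaging reduces the mean square, except at a few frequencies.

\begin{lemma}\label{l:bessel}
Let $j \in \{1,2,3\}$ and $0 < s \leq t \leq 1$. Let $\mathcal{A}$ be a separated subset of a unit cube such that $T_{j-1}(\al) \geq s$ and $T_j(\al) \leq t$ for all $\al \in \mathcal{A}$. Then
$$
\#\mathcal{A} \ll \frac{t}{s}\, (st)^{-\theta}.
$$
\end{lemma}

\begin{proof}
Write $\x = (\uu,\y,\z)$, where $\y = \x_j$. The tuple $\uu$ is empty if $j=1$, and $\z$ is empty if $j=3$. For $\al \in \mathcal{A}$, define
$$
U_{\al}(\y) = \frac{1}{T_{j-1}(\al)}\, \EE_{\uu}\, \overline{\mathcal{S}_{j-1}(\al;\uu)}\, \mathcal{S}_j(\al;\uu,\y).
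$$
By the definition of $\mathcal{S}_{j-1}$ we have $\EE_{\y}\, w(\y)U_{\al}(\y) = 1$. Summing over $\al$ and applying the Cauchy--Schwarz inequality, we get
\begin{equation}\label{halasz}
(\#\mathcal{A})^2 \leq \EE_{\y} \Bigl| \sum_{\al \in \mathcal{A}} U_{\al}(\y) \Bigr|^2 \leq \sum_{\al,\al' \in \mathcal{A}} |\langle U_{\al}, U_{\al'} \rangle|,
\end{equation}
where $\langle U,U' \rangle = \EE_{\y}\, U(\y)\overline{U'(\y)}$. We bound the inner products in two ways.

First, the Cauchy--Schwarz inequality in $\uu$ gives
$$
\EE_{\y}|U_{\al}(\y)|^2 \leq \frac{T_j(\al)}{T_{j-1}(\al)} \leq \frac{t}{s},
$$
and hence $|\langle U_{\al},U_{\al'} \rangle| \leq t/s$.

Second, the quantity $T_{j-1}(\al)T_{j-1}(\al')\langle U_{\al},U_{\al'} \rangle$ equals
$$
\EE_{\uu,\uu',\y}\, \overline{\mathcal{S}_{j-1}(\al;\uu)}\, \mathcal{S}_j(\al;\uu,\y)\, \mathcal{S}_{j-1}(\al';\uu')\, \overline{\mathcal{S}_j(\al';\uu',\y)}.
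$$
We expand the four factors. The weights involve only the new variables of summation, and not $\uu$, $\uu'$ or $\y$. So the absolute value of this expression is at most the maximum over $\y_0,\z_0,\z,\y_0',\z_0',\z'$ of $|\EE_{\uu,\uu',\y}\, e(\Theta)|$, where
$$
\Theta = \al\cdot\bigl( \F(\uu,\y,\z) - \F(\uu,\y_0,\z_0) \bigr) - \al'\cdot\bigl( \F(\uu',\y,\z') - \F(\uu',\y_0',\z_0') \bigr).
$$
Substitute $\uu' = \uu + \vv$ and fix $\vv$. Then $(\uu,\y)$ runs over a box, and $\Theta$ is a polynomial in $(\uu,\y)$ of degree at most $d$. Its part of degree $d$ is
$$
(\al-\al')\cdot\bigl( \f(\uu,\y,\0) - \f(\uu,\0,\0) \bigr) = (\al-\al')\cdot\g^{(j)}(\uu,\y).
$$
Each coordinate of $\vv$ takes fewer than $2P$ values. Therefore $|\EE_{\uu,\uu',\y}\, e(\Theta)| \leq 2^n\Sigma(\al-\al')$, where $\Sigma$ is defined by \eqref{Sigma} with $\g = \g^{(j)}$.

Together, the two bounds give
$$
|\langle U_{\al},U_{\al'} \rangle| \ll s^{-2} \min\bigl(st, \Sigma(\al-\al')\bigr).
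$$
For each $\al'$, the set $\mathcal{A}-\al'$ is a separated subset of a unit cube. So \eqref{halasz} and Lemma~\ref{l:large} yield $(\#\mathcal{A})^2 \ll \#\mathcal{A}\cdot s^{-2}(st)^{1-\theta}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:mean}]
Let $0 < \delta \leq 1$, and let $\mathcal{A}$ be a maximal separated subset of
$$
\mathfrak{c}_\delta = \{\al \in \mathfrak{c} : |\mathcal{S}(\al)| \geq \delta\}.
$$
Put $(t_0,t_1,t_2,t_3) = (\delta^2, \delta^{3/2}, \delta^{5/6}, 1)$. Every $\al \in \mathcal{A}$ satisfies $T_0(\al) \geq t_0$ and $T_3(\al) \leq t_3$. If $j \geq 1$ is the least index with $T_j(\al) \leq t_j$, then $T_{j-1}(\al) \geq t_{j-1}$. Applying Lemma~\ref{l:bessel} for each $j$, we obtain
$$
\#\mathcal{A} \ll \delta^{-\frac12 - \frac{7\theta}{2}} + \delta^{-\frac23 - \frac{7\theta}{3}} + \delta^{-\frac56 - \frac{5\theta}{6}} \ll \delta^{-\varrho_0}
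$$
for some $\varrho_0 < 1$, because $\theta < 1/7$. By maximality, every point of $\mathfrak{c}_\delta$ lies within $P^{-d}$ of $\mathcal{A}$. Thus $\mathfrak{c}_\delta$ has measure $O(\delta^{-\varrho_0}P^{-Rd})$. Since $|\mathcal{S}| \leq 1$, a dyadic summation over $\delta$ proves the proposition for any $\varrho \in (\varrho_0,1)$.
\end{proof}

We shall use the proposition in the following form. Let $M \geq 1$, and suppose that $|w_i| \leq M$ for all $i$. Suppose also that for one index $l$ we have $|\EE_x\, w_l(x)e(\psi(x))| \leq \eta$ for every $\psi \in \RR[x]$ of degree at most $d$. Averaging over $x_l$ first shows that $|\mathcal{S}| \leq M^{n-1}\eta$. Writing $|\mathcal{S}| = |\mathcal{S}|^{1-\varrho}|\mathcal{S}|^{\varrho}$, we deduce that
\begin{equation}\label{transfer}
\int_{\mathfrak{c}} |\mathcal{S}(\al)| \d\al \ll M^n \eta^{1-\varrho} P^{-Rd}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:minor}]
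Let $S_z$ be defined in the same way as $S$, with $\Lambda_z$ in place of $\Lambda^*$. Put $A = (n+1)/(1-\varrho)$. Fix $z \geq 2$, let $z_k = 2^kz$, and let $k_0$ be the largest integer with $z_{k_0} \leq (\log P)^{2A}$. For $P$ large we have
$$
S - S_z = (S - S_{z_{k_0}}) + \sum_{0 \leq k < k_0} (S_{z_{k+1}} - S_{z_k}).
$$
By changing the weight in one variable at a time, we write each bracket as a sum of $n$ terms of the form $P^n\mathcal{S}$, in which one weight is a difference. The condition $\x \in P\mathcal{B}$ is absorbed into the weights. By Lemma~\ref{l:cramer}, we may apply \eqref{transfer} to the first bracket with $M \ll \log P$ and $\eta \ll (\log P)^{-A}$. For $S_{z_{k+1}} - S_{z_k}$ we may take $M \ll \log z_k$ and $\eta \ll z_k^{-1/2}$. It follows that
\begin{equation}\label{approx}
P^{Rd-n} \int_{\mathfrak{c}} |S - S_z| \d\al \ll \frac{1}{\log P} + \sum_{k \geq 0} \frac{(\log z_k)^n}{z_k^{(1-\varrho)/2}} \ll \frac{1}{\log P} + z^{-\frac{1-\varrho}{3}},
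\end{equation}
with an implied constant independent of $z$ and $\mathfrak{c}$. Taking $z=2$ and applying Proposition~\ref{p:mean} to $S_2$ gives \eqref{L1}.

Now fix $\mathfrak{c}$ and $\ve>0$. By \eqref{approx}, we can fix $z$ so that $\int_{\mathfrak{c}}|S-S_z| \leq \ve P^{n-Rd}$ for large $P$. By Proposition~\ref{p:mean}, we can then fix $\delta \in (0,1/2]$ so that the set where $|S_z| \leq \delta P^n$ contributes at most $\ve P^{n-Rd}$ to $\int_{\mathfrak{c}}|S_z|$. To prove \eqref{minor}, it remains to find $Q$, independent of $P$, such that
\begin{equation}\label{inclusion}
\{ \al \in \mathfrak{c} : |S_z(\al)| > \delta P^n \} \subseteq \mathfrak{M}(Q)
\end{equation}
for all large $P$. In the rest of the proof, implied constants may depend on $z$, $\delta$ and $\mathfrak{c}$.

Let $\al$ lie in the left-hand side of \eqref{inclusion}. The function $\Lambda_z$ is a combination of the additive characters modulo $W_z$, with coefficients of modulus at most $1$. So there is a linear form $\lambda$ with coefficients in $W_z^{-1}\ZZ$ such that
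$$
\Bigl| \sum_{\x \in P\mathcal{B} \cap \ZZ^n} e\bigl(\al\cdot\F(\x) + \lambda(\x)\bigr) \Bigr| \geq \delta W_z^{-n} P^n.
$$
By Lemma~\ref{l:inverse}, there is a polynomial $G \in \QQ[\x]$, with no constant term and with denominator $O(1)$, such that the coefficients of degree $j$ in $\al\cdot\F - G$ are $O(P^{-j})$ for $1 \leq j \leq d$.

Since $\mathfrak{c}$ is bounded, $G$ belongs to a finite set which does not depend on $P$. The members of this set outside the real span of $F_1,\ldots,F_R$ are at a positive distance from that span, so they cannot occur for large $P$. Hence $G = \ba\cdot\F$, where $\ba$ lies in a fixed finite subset of $\Gamma$. The coefficients of $(\al-\ba)\cdot\f$ are $O(P^{-d})$, and so $|\al-\ba| \ll P^{-d}$ by the linear independence of $f_1,\ldots,f_R$. This proves \eqref{inclusion}.
\end{proof}

\section{The major arcs}\label{s:major}

Only a bounded number of arcs, each of width $O(P^{-d})$, remain to be considered.

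\begin{lemma}\label{l:major}
For each $\ba \in \Gamma$ we have
\begin{equation}\label{limit}
P^{-n} S(\ba + P^{-d}\ga) \to \mathfrak{G}(\ba)\, \mathfrak{I}(\ga) \qquad (P \to \infty),
\end{equation}
uniformly for $\ga$ in any bounded set. Moreover, $\mathfrak{I} \in L^1(\RR^R)$, and
$$
\sum_{\ba \in \Gamma \cap \mathfrak{c}} |\mathfrak{G}(\ba)| \ll 1
$$
uniformly over unit cubes $\mathfrak{c}$.
\end{lemma}

\begin{proof}
Let $q\,\ba\cdot\F \in \ZZ[\x]$. For $\x \in P\mathcal{B}$ and bounded $\ga$, we have
$$
e\bigl((\ba + P^{-d}\ga)\cdot\F(\x)\bigr) = e(\ba\cdot\F(\x))\, e(\ga\cdot\f(\x/P)) + O(P^{-1}).
$$
The first factor has period $q$ in each variable, and the second is a uniformly Lipschitz function of $\x/P$. So \eqref{limit} follows from the prime number theorem in progressions to the fixed modulus $q$.

Let $\Gamma'$ be a finite subset of $\Gamma \cap \mathfrak{c}$, and let $Q \geq 1$. For large $P$, the sets $\{|\al-\ba| \leq QP^{-d}\}$ with $\ba \in \Gamma'$ are disjoint and are covered by $3^R$ unit cubes. Letting $P \to \infty$ in \eqref{L1} gives
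$$
\sum_{\ba \in \Gamma'} |\mathfrak{G}(\ba)| \int_{|\ga| \leq Q} |\mathfrak{I}(\ga)| \d\ga \ll 1,
$$
uniformly in $\mathfrak{c}$, $\Gamma'$ and $Q$. Taking $\Gamma' = \{\0\}$ shows that $\mathfrak{I} \in L^1(\RR^R)$. Taking $Q=1$ gives the last assertion, since $\mathfrak{I}$ is continuous and $\mathfrak{I}(\0)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:asymptotic}]
Absolute convergence follows from Lemma~\ref{l:major} and the rapid decay of $\widehat{K}$. By Fourier inversion, the sum in the theorem equals
$$
\int_{\RR^R} \widehat{K}(\al)\, S(\al)\, e(-\al\cdot\ta) \d\al.
$$
Let $\ve>0$. By \eqref{L1}, the complement of a suitable finite union of unit cubes contributes at most $\ve P^{n-Rd}$ to $\int|\widehat{K}S|$. We apply \eqref{minor} to each cube in this union. Thus, for $Q$ large and $P$ large in terms of $Q$, the complement of $\mathfrak{M}(Q)$ contributes at most $2\ve P^{n-Rd}$.

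For large $P$ the arcs of $\mathfrak{M}(Q)$ are disjoint. By \eqref{limit}, their contribution is $P^{n-Rd}$ times
$$
\sum_{\ba \in \Gamma(Q)} \mathfrak{G}(\ba)\widehat{K}(\ba)e(-\ba\cdot\ta) \int_{|\ga| \leq Q} \mathfrak{I}(\ga)\, e(-P^{-d}\ga\cdot\ta) \d\ga + o(1).
$$
For large $Q$, the first term is within $\ve$ of $\mathfrak{S}(\ta)\mathfrak{J}(P^{-d}\ta)$. All these estimates are uniform in $\ta$, so the asymptotic formula follows.

Finally, $\mathfrak{I}$ is the characteristic function of the image under $\f$ of Lebesgue measure on $\mathcal{B}$. Since $\mathfrak{I}$ is integrable, this measure has the continuous density $\mathfrak{J}$. Suppose that $\f$ is a submersion at an interior point $\x_0$ of $\mathcal{B}$. By the implicit function theorem, the measure is at least a positive multiple of Lebesgue measure near $\f(\x_0)$. Hence $\mathfrak{J}(\f(\x_0))>0$.
\end{proof}

For the rest of this section and the next, $R=1$, $\mathcal{B} = (0,1]^n$, and $F$ is an irrational form satisfying \eqref{rank}. Then $\Gamma = \{0\}$ and $\mathfrak{S}(\tau) = \int K$.

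\begin{proof}[Proof of Theorem~\ref{t:main}]
The real points of $V_F^*$ form an algebraic set of dimension at most $n-2$, so their complement in $(0,1)^n$ is connected and dense. By homogeneity $F$ changes sign on this complement, and therefore has a nonsingular zero in $(0,1)^n$. Thus $c_F = \mathfrak{J}(0)$ is positive. Approximating the indicator function of $I$ from above and below by smooth functions, we deduce from Theorem~\ref{t:asymptotic} that
\begin{equation}\label{weighted}
\sum_{\substack{\p \in [1,P]^n \\ F(\p) \in I}} \log p_1 \cdots \log p_n \sim c_F |I| P^{n-d}.
\end{equation}

It remains to remove the weights. Let $A = (n+1)/(1-\varrho)$, and choose $K \geq 0$ with $K \geq 1$ on $I$. Fix $l$, let $w_l$ be the indicator function of $[1,P(\log P)^{-A}]$, and let $w_i = 1$ for $i \neq l$. Fourier inversion and \eqref{transfer} show that the number of integer points $\x \in [1,P]^n$ with $F(\x) \in I$ and $x_l \leq P(\log P)^{-A}$ is $O(P^{n-d}(\log P)^{-n-1})$. Such points are negligible both in \eqref{weighted} and in $N_F(I;P)$. At every other prime point the weight is $(1+o(1))(\log P)^n$, and the theorem follows.
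\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gaps}]
Choose $\x_0 \in (0,1)^n$ with $\nu = F(\x_0) > 0$. Euler's identity gives $\nabla F(\x_0) \neq \0$, so $\mathfrak{J}(\nu)>0$. Let $\ve>0$, and let $K \geq 0$ be supported in $(-\ve,\ve)$ with $\int K > 0$. Take $P = \lfloor (\tau/\nu)^{1/d} \rfloor$, so that $P^{-d}\tau \to \nu$ as $\tau \to \infty$. By Theorem~\ref{t:asymptotic}, for every large $\tau$ there is a prime point with $|F(\p)-\tau| < \ve$.
\end{proof}

\section{Shrinking intervals}\label{s:power}

For Theorem~\ref{t:power} we need a power saving away from the origin. As in~\cite[Section~3]{dy}, pure monomials are treated by Weyl sums over primes, and mixed monomials by the Cauchy--Schwarz inequality. The size of the saving is not important here.

\begin{lemma}\label{l:monomial}
There exists $C = C(d,n) \geq 1$ with the following property. Let $0 < c \leq 1/(2C)$, let $P$ be large in terms of $c$, and suppose that $|S(\alpha)| \geq P^{n-c}$. Then for every coefficient $\mu$ of $F$ there is a positive integer $q \leq P^{Cc}$ with $\|q\alpha\mu\| \leq P^{Cc-d}$.
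\end{lemma}

\begin{proof}
We take $C \geq 4^d$, and we may assume that $\alpha\mu \neq 0$. Suppose first that $\mu$ is the coefficient of $x_i^d$. By fixing the other variables, we find $\psi \in \RR[x]$ of degree $d$, with leading coefficient $\alpha\mu$, such that
\begin{equation}\label{onevar}
\Bigl|\sum_{p \leq P} (\log p)\, e(\psi(p))\Bigr| \gg P^{1-c}.
\end{equation}
Put $L = P^{4^dc} \leq P^{1/2}$. By Dirichlet's theorem, there are coprime integers $a$ and $q$ with $1 \leq q \leq P^d/L$ and $|q\alpha\mu - a| < LP^{-d}$. Harman's estimate~\cite[Theorem~1]{harman} states that, when $|\alpha\mu - a/q| < q^{-2}$, the sum in \eqref{onevar} is
$$
\ll P^{1+\ve} \bigl( q^{-1} + P^{-1/2} + qP^{-d} \bigr)^{4^{1-d}}.
$$
If $q > L$, this is $O(P^{1+\ve-4c})$, which contradicts \eqref{onevar}. So $q \leq L$, as required.

Now suppose that $\mu$ is the coefficient of a monomial involving $x_i$ and at least one other variable. Write $x = x_i$, and let $\y$ denote the other variables. Two applications of the Cauchy--Schwarz inequality give
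$$
\Bigl| \frac{S(\alpha)}{(P\log P)^n} \Bigr|^4 \leq \EE_{x,x',\y,\y'}\, e\bigl( \alpha ( F(x,\y) - F(x',\y) - F(x,\y') + F(x',\y') ) \bigr).
$$
The phase is a form of degree $d$ in $2n$ variables, and $\alpha\mu$ is one of its coefficients. The result follows from Lemma~\ref{l:inverse} with $\delta = P^{-5c}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:power}]
By hypothesis, $F$ has nonzero coefficients $\mu_1$ and $\mu_2$ whose ratio $\lambda = \mu_1/\mu_2$ satisfies $\|k\lambda\| \gg k^{-\omega}$ for all $k \in \NN$ and some $\omega>0$. We claim that, if $c>0$ is small enough and $P$ is large, then
\begin{equation}\label{saving}
|S(\alpha)| \leq P^{n-c} \qquad (1 \leq |\alpha| \leq P^c).
\end{equation}
If not, then Lemma~\ref{l:monomial} gives integers $a_i$ and $1 \leq q_i \leq P^{Cc}$ with $|q_i\alpha\mu_i - a_i| \leq P^{Cc-d}$ for $i=1,2$. Since $|\alpha| \geq 1$, we have $a_2 \neq 0$. Eliminating $\alpha$, we find that
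$$
|\lambda a_2q_1 - a_1q_2| \ll P^{2Cc-d} \qquad \text{and} \qquad 1 \leq |a_2q_1| \ll P^{3Cc}.
$$
This is impossible if $(3\omega+2)Cc < d$, and the claim follows.

Put $\eta = c(1-\varrho)/3$ and $\Delta = P^{-\eta}$. Let $K \geq 0$ be supported in $(-1,1)$ with $\int K = 1$. Then
$$
\Delta^{-1} \sum_{\p \in [1,P]^n} \Lambda^*(\p)\, K\Bigl( \frac{F(\p)-\tau}{\Delta} \Bigr) = \int_{\RR} \widehat{K}(\Delta\alpha)\, S(\alpha)\, e(-\alpha\tau) \d\alpha.
$$
We divide the integral into three ranges. Since $\Gamma=\{0\}$, it follows from \eqref{minor} and Lemma~\ref{l:major} that the range $|\alpha| \leq 1$ contributes $(c_F+o(1))P^{n-d}$. By \eqref{saving} and Proposition~\ref{p:mean}, the range $1 \leq |\alpha| \leq P^{2\eta}$ contributes
$$
\ll P^{2\eta} \cdot P^{(n-c)(1-\varrho)} \cdot (P\log P)^{n\varrho} P^{-d} = o(P^{n-d}).
$$
By \eqref{L1} and the bound $\widehat{K}(t) \ll |t|^{-3}$, the range $|\alpha| \geq P^{2\eta}$ contributes $O(P^{n-d-\eta})$.

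Hence there are $\gg P^{n-d-\eta}(\log P)^{-n}$ prime points in $[1,P]^n$ with $|F(\p)-\tau| < P^{-\eta}$. Each of them satisfies the inequality in the theorem, and their number tends to infinity with $P$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{l:cramer}}\label{A}

Write $Z(X) = \exp((\log X)^{1/10})$. The case of polynomial phases in~\cite[Theorem~1.1(ii)]{mstt} states that
\begin{equation}\label{mstt}
\sum_{X < x \leq X + X^{3/4}} \bigl( \Lambda(x) - \Lambda_{Z(X)}(x) \bigr) e(\psi(x)) \ll_{A,d} X^{3/4}(\log X)^{-A},
\end{equation}
uniformly over $\psi \in \RR[x]$ of degree at most $d$, where $\Lambda$ is the von Mangoldt function. We shall prove that
\begin{equation}\label{stable}
\sum_{x \in J'} \bigl( \Lambda_{z'}(x) - \Lambda_z(x) \bigr) e(\psi(x)) \ll_d Hz^{-1/2} \qquad (2 \leq z \leq z' \leq Z(P))
\end{equation}
for any set $J'$ of $H \geq P^{1/2}$ consecutive positive integers.

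The lemma follows from these two estimates. Indeed, we may replace $\Lambda^*$ by $\Lambda$ and discard the integers $x \leq P^{9/10}$. We cut the rest of $J$ into intervals $(X,X+X^{3/4}]$ and a remainder of length at most $P^{3/4}$. On each of these intervals we use \eqref{mstt}, and then compare $\Lambda_{Z(X)}$ with $\Lambda_z$ by \eqref{stable}. This is sufficient because $Z(X)^{-1/2} \ll (\log P)^{-A}$.

To prove \eqref{stable}, we may assume by dyadic summation that $z' \leq 2z$, and then that $z$ is large. Let $k = \lceil \log z \rceil$ and $D = (2z)^k$. Thus $\log D \ll (\log z)^2$ and $D = P^{o(1)}$. For $y \in \{z,z'\}$, put
$$
\lambda_y(x) = \frac{W_y}{\varphi(W_y)} \sum_{\substack{r \mid \gcd(x,W_y) \\ \omega(r) < k}} \mu(r),
$$
where $\mu$ is the M\"obius function and $\omega(r)$ is the number of prime factors of $r$. By the Bonferroni inequalities,
$$
|\Lambda_y(x) - \lambda_y(x)| \ll (\log z)\, \#\{ r \mid \gcd(x,W_y) : \omega(r) = k \}.
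$$
All the divisors $r$ here are at most $D$. So the mean of $|\Lambda_y - \lambda_y|$, over $J'$ or over a full period, is
\begin{equation}\label{bonferroni}
\ll (\log z) \Bigl( \frac{1}{k!} \Bigl( \sum_{p < 2z} \frac1p \Bigr)^k + \frac{D}{H} \Bigr) \ll z^{-1}.
\end{equation}
It therefore suffices to prove \eqref{stable} with $\lambda_y$ in place of $\Lambda_y$. This is immediate if
$$
\Bigl| \sum_{x \in J',\ r \mid x} e(\psi(x)) \Bigr| \leq HD^{-2} \qquad \text{for all } r \leq D.
$$

Suppose that this fails for some $r$. We detect the condition $r \mid x$ by additive characters, translate $J'$ to $\{1,\ldots,H\}$, and apply Lemma~\ref{l:inverse}. This gives a factorisation $e(\psi(x)) = \chi(x)e(\psi_1(x))$ on $J'$, in which $|\chi|=1$, the function $\chi$ has a period $q \leq D^{O(1)}$, and $|\psi_1'| \leq D^{O(1)}/H$.

Cut $J'$ into intervals of length about $H^{1/2}$. On each of them, $e(\psi_1)$ is constant up to an error $D^{O(1)}H^{-1/2}$. Write $\mathcal{M}$ for the mean value of a periodic function. The function $\mathbf{1}_{r \mid x}\,\chi(x)$ has period at most $qD$ for every $r \leq D$. So the average of $\lambda_y\chi$ over each short interval is
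$$
\mathcal{M}(\lambda_y\chi) + O\bigl(D^{O(1)}H^{-1/2}\bigr) = \mathcal{M}(\Lambda_y\chi) + O(z^{-1}),
$$
by \eqref{bonferroni}. By the Chinese remainder theorem, $\mathcal{M}(\Lambda_y\chi)$ is the average of $\chi$ over the residues modulo $q$ which are coprime to $\gcd(q,W_y)$. Hence
$$
|\mathcal{M}(\Lambda_{z'}\chi) - \mathcal{M}(\Lambda_z\chi)| \leq 2\sum_{\substack{p \mid q \\ p \geq z}} \frac1p \ll \frac{\log q}{z} \ll z^{-1/2}.
$$
Summing over the short intervals gives \eqref{stable}. \qed

\begin{thebibliography}{99}

\bibitem{bg} V. Bentkus and F. G\"otze, \emph{Lattice point problems and distribution of values of quadratic forms}, Ann. of Math. (2) \textbf{150} (1999), 977--1027.

\bibitem{birch} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.

\bibitem{bp} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

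\bibitem{bourgain} J. Bourgain, \emph{On $\Lambda(p)$-subsets of squares}, Israel J. Math. \textbf{67} (1989), 291--311.

\bibitem{cook} B. Cook and \'A. Magyar, \emph{Diophantine equations in the primes}, Invent. Math. \textbf{198} (2014), 701--737.

\bibitem{cookharman} R. J. Cook and G. Harman, \emph{The values of additive forms at prime arguments}, Rocky Mountain J. Math. \textbf{36} (2006), 1153--1164.

\bibitem{davenport} H. Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, 2nd ed., Cambridge University Press, 2005.

\bibitem{dh} H. Davenport and H. Heilbronn, \emph{On indefinite quadratic forms in five variables}, J. London Math. Soc. \textbf{21} (1946), 185--193.

\bibitem{dl} H. Davenport and D. J. Lewis, \emph{Gaps between values of positive definite quadratic forms}, Acta Arith. \textbf{22} (1972), 87--105.

\bibitem{dy} Y. Diao and S. Yamagishi, \emph{Prime points on smooth hypersurfaces}, arXiv:2610.09735.

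\bibitem{emm} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. (2) \textbf{147} (1998), 93--141.

\bibitem{gk} A. Ghosh and V. V. Kumaraswamy, \emph{Some new results in quantitative Diophantine approximation}, arXiv:2111.12069.

\bibitem{gotze} F. G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. \textbf{157} (2004), 195--226.

\bibitem{harman} G. Harman, \emph{Trigonometric sums over primes I}, Mathematika \textbf{28} (1981), 249--254.

\bibitem{kmtt} B. Krause, H. Mousavi, T. Tao and J. Ter\"av\"ainen, \emph{Pointwise convergence of bilinear polynomial averages over the primes}, arXiv:2409.10510.

\bibitem{liuzhao} J. Liu and L. Zhao, \emph{On forms in prime variables}, Trans. Amer. Math. Soc. \textbf{376} (2023), 8621--8656.

\bibitem{margulis} G. A. Margulis, \emph{Formes quadratiques ind\'efinies et flots unipotents sur les espaces homog\`enes}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{304} (1987), 249--253.

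\bibitem{mstt} K. Matom\"aki, X. Shao, T. Tao and J. Ter\"av\"ainen, \emph{Higher uniformity of arithmetic functions in short intervals I. All intervals}, Forum Math. Pi \textbf{11} (2023), e29.

\bibitem{muller} W. M\"uller, \emph{Systems of quadratic Diophantine inequalities and the value distribution of quadratic forms}, Monatsh. Math. \textbf{153} (2008), 233--250.

\bibitem{ramachandra} K. Ramachandra, \emph{On the sums $\sum_{j=1}^K \lambda_jf_j(p_j)$}, J. Reine Angew. Math. \textbf{262/263} (1973), 158--165.

\bibitem{myerson} S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. \textbf{213} (2018), 205--235.

\bibitem{schwarz} W. Schwarz, \emph{\"Uber die L\"osbarkeit gewisser Ungleichungen durch Primzahlen}, J. Reine Angew. Math. \textbf{212} (1963), 150--157.

\bibitem{tz} T. Tao and T. Ziegler, \emph{Polynomial patterns in the primes}, Forum Math. Pi \textbf{6} (2018), e1; numbering as in arXiv:1603.07817.

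\bibitem{vaughan} R. C. Vaughan, \emph{Diophantine approximation by prime numbers, II}, Proc. London Math. Soc. (3) \textbf{28} (1974), 385--401.

\end{thebibliography}

\end{document}
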